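# Nonparanormal Data Are as Informative as Gaussian Data up to Nearly Linear Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how much information about dependence is lost when $n$ Gaussian samples in $\mathbb R^D$ are observed through unknown increasing transformations of their coordinates. Earlier work answers this question locally in fixed dimension, or one procedure at a time in high dimension. For well-conditioned latent correlation matrices, we answer it for all procedures at once. From the ranks, we construct a matrix whose law is within total variation distance $O(\sqrt{D/n}\,\log^3 n)$ of that of the unobserved Gaussian sample correlation matrix, whenever $D\le n/\log^8 n$. The two experiments are therefore asymptotically equivalent in Le Cam's sense, and the nonparanormal and Gaussian minimax risks agree asymptotically for every bounded loss. We also prove that equivalence fails once $D$ is of order $n/\log\log n$. This locates the critical dimension up to logarithmic factors.

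## 1 Introduction

This paper asks what it costs, for inference about dependence, to replace the Gaussian model by the nonparanormal (Gaussian copula) model. The larger model allows arbitrary continuous marginals. It is used for graphical modeling (Liu et al., 2009), covariance estimation, and information estimation (Singh & Póczos, 2017), always in the hope that its robustness is nearly free. Support for this hope comes from two settings:

1. **Fixed dimension:** Rank likelihood ratios have the same local limit as Gaussian likelihood ratios with unknown variances (Klaassen & Wellner, 1997; Hoff et al., 2014).
2. **Growing dimension:** Particular rank-based estimators match their Gaussian counterparts in particular respects, usually in rate of convergence (Liu et al., 2012; Xue & Zou, 2012).

Results of the second kind need a new analysis for each problem, and that analysis can leave a large gap. For mutual information, Singh & Póczos (2017) obtained squared error of order $D^2/n$, against $D/n$ for Gaussian data. They asked whether this gap is real, what happens under structural assumptions, and whether other Gaussian multivariate procedures have nonparanormal versions.

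The **main goal of this paper** is to replace such case-by-case comparisons with one theorem. When $D\le n/\log^8 n$, every procedure based on the Gaussian sample correlation matrix has a rank-based version with asymptotically the same distribution. No sparsity is assumed. When $D\gtrsim n/\log\log n$, this statement is false.

**Paper Organization:** Section 2 formalizes the problem, and Section 3 reviews earlier work. Section 4 constructs the estimator. Sections 5 and 6 state the upper and lower bounds, which are proved in the Appendix. Section 7 illustrates their use, and Section 8 lists open questions.

## 2 Problem statement and notation

**Definition 1 (Nonparanormal distribution).** We write $X\sim\mathcal{NPN}(\Sigma;f)$ if $f_1,\dots,f_D$ are strictly increasing and $Z=(f_1(X_1),\dots,f_D(X_D))$ has law $P=\mathcal N(0,\Sigma)$, where $\Sigma$ is a correlation matrix.

Fix $\kappa>1$. Let $\Theta$ be the set of $D\times D$ correlation matrices with all eigenvalues in $[1/\kappa,\kappa]$. Given $n$ i.i.d. samples, let $R$ be the $n\times D$ matrix of within-column ranks. Let $S$ be the Pearson sample correlation matrix of the latent vectors $Z_1,\dots,Z_n$. The laws of $R$ and $S$ depend only on $\Sigma$. We always observe $R$, and we would observe $S$ if the data were Gaussian with unknown means and variances.

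**Lemma 2.** *There is a Markov kernel, not depending on $\Sigma$, that maps the law of $S$ to the law of $R$.*

*Proof.* Let $\tilde Z$ be the latent data matrix with columns centered and scaled to unit length. Its law is invariant under the $n\times n$ orthogonal matrices that fix $(1,\dots,1)^T$, and $S=\tilde Z^T\tilde Z$ determines its orbit. Given $S$, the matrix $\tilde Z$ is thus uniform on that orbit, and $R$ is a function of $\tilde Z$. ∎

Because of Lemma 2, Le Cam's distance between the two experiments reduces to a single deficiency.

**Definition 3 (Le Cam distance).** With the infimum taken over Markov kernels $\mathsf K$,
$$\Delta_{n,D}:=\inf_{\mathsf K}\ \sup_{\Sigma\in\Theta}\ d_{TV}\big(\mathsf K(R),\,S\big).$$

**Formal Problem Statement:** *For which sequences $D=D_n$ does $\Delta_{n,D}\to0$?*

**Other notation:** We write $L=\log n$ and $\Phi$ for the standard normal CDF. The constants $c,C>0$ depend only on $\kappa$ and may change between occurrences. The Euclidean, operator, Frobenius and $L^q$ norms are $|\cdot|$, $\|\cdot\|_{op}$, $\|\cdot\|_F$ and $\|\cdot\|_q$. For a signed measure, $\|\nu\|_{TV}=\sup_{|h|\le1}\int h\,d\nu$, and $d_{TV}$ is half this norm of the difference of two laws. A vector $V$ is $s^2$-sub-Gaussian if $\mathbb Ee^{\langle t,V\rangle}\le e^{s^2|t|^2/2}$ for all $t$.

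## 3 Related Work and Our Contributions

### 3.1 The Nonparanormal

Klaassen & Wellner (1997) proved that the normal scores correlation is efficient when $D=2$. Hoff (2007) developed inference from the rank likelihood. The closest predecessor of our work is Hoff et al. (2014), who identified the local limit of that likelihood for fixed $D$. Segers et al. (2014) attained the resulting information bound in structured models.

For growing $D$, Liu et al. (2009) introduced truncated normal scores. Liu et al. (2012) and Xue & Zou (2012) obtained Gaussian rates for sparse graphical models. Recently, Karamikabir & Arashi (2026) studied the limiting spectrum of the normal scores matrix. These results control selected norms or statistics, and do not compare the laws of the whole matrices.

### 3.2 Information Estimation and Wishart Approximation

For Gaussian data, Cai et al. (2015) analyzed the log-determinant of the sample covariance matrix, and Zhao (2026) proved a general central limit theorem for $\log\det S$. Singh & Póczos (2017) treated nonparanormal data. They also showed that ranks lose information as a correlation approaches $1$, so some restriction on $\Sigma$ is needed here.

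Bubeck & Ganguly (2018) compared Gram matrices of i.i.d. log-concave entries with Gaussian Wigner matrices in total variation. That comparison requires $n\gg D^3$. We compare directly with the Wishart law.

Our proof borrows Lindeberg's replacement method, sample splitting as used for asymptotic equivalence by Nussbaum (1996), and the extraction of a smooth component from a density, as in Bally & Caramellino (2016). Lemma 11 uses Mehler's formula with a random rotation, in the spirit of Diakonikolas et al. (2017).

Our **main contributions** are:

1. An explicit rank-based matrix that is close to $S$ in total variation for $D\le n/\log^8n$ (Theorem 6).
2. Asymptotic equality of nonparanormal and Gaussian minimax risks in this range, for every bounded loss and every subset of $\Theta$ (Corollary 7).
3. A proof that no rank-based construction achieves equivalence for $D\gtrsim n/\log\log n$ (Theorem 8).

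## 4 A Nonparanormal Correlation Estimator

The estimator modifies the usual normal scores so that its rows can be analyzed one at a time. Let $m=\lfloor n/4\rfloor$. Split the samples into consecutive blocks $\mathcal B_1,\dots,\mathcal B_4$, the first three of size $m$. Draw independent variables $U_{ij}\sim\mathrm{Unif}[-1,1]$ and $\zeta_j\sim\mathcal N(0,1)$.

### 4.1 Sequential Gaussianization

Let $F_{k,j}$ be the empirical CDF of $X_{1j},\dots,X_{kj}$. Put $\omega=L/\sqrt n$ and $\tau_k=L^2/k$. For $L^3\le k\le m$, define
$$G_{k,j}(x,u)=\Phi^{-1}\big(\max\{\tau_k,\min\{F_{k,j}(x),1-\tau_k\}\}\big)+\omega u .$$
For $0\le k<L^3$, define $G_{k,j}(x,u)=\omega u$. Sample $i$ uses the index $k(i)=\min(i-1,m)$, so its transformation depends only on earlier samples.

### 4.2 Calibration

Let $\hat\mu_{k,j}$ and $\hat\sigma_{k,j}^2$ be the empirical mean and variance of $\{G_{k,j}(X_{ij},U_{ij}):i\in\mathcal B_2\}$. For every $i\le n$, set
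$$\hat Y_{ij}=\frac{G_{k(i),j}(X_{ij},U_{ij})-\hat\mu_{k(i),j}}{\hat\sigma_{k(i),j}} .$$

### 4.3 Regularization and estimating $\Sigma$

Let $T(y)=(y,yy^T)$. Let $\Psi(s,W)$ be the matrix $W-ss^T/n$ rescaled to unit diagonal, or the identity if that matrix is not positive definite. For $D<n$ we have $S=\Psi(\sum_iT(Z_i))$. Our estimator is
$$\hat\Sigma=\Psi\Big(\sum_{i=1}^nT(\hat Y_i)+\big(0,\,L^2\operatorname{diag}(\zeta)\big)\Big).$$
It depends on the data only through $R$.

## 5 Upper Bounds on the Le Cam Distance

In this section and in Appendices A and B, $D\le n/L^8$ and $n$ exceeds a constant depending on $\kappa$.

A heuristic explains the difficulty. Ranking perturbs each entry of $S$ by about $1/n$, for a Frobenius error of about $D/n$. A fixed shift of Frobenius norm $n^{-1/2}$ is already detectable. A pathwise comparison with $S$ should therefore stop near $D=\sqrt n$, and going further requires cancellation in the distribution.

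Since $\hat\Sigma$ depends only on ranks, we may take $X_i=Z_i$. Holding $F_{k,j}$ fixed, let $y_{k,j}$ be the increasing affine rescaling of $G_{k,j}$ that has mean $0$ and variance $1$ under $\mathcal N(0,1)\otimes\mathrm{Unif}[-1,1]$. Let $Q_k$ be the law of $(y_{k,j}(Z_j,U_j))_{j\le D}$ for a fresh pair $(Z,U)$. Put $\varepsilon_k=L/\sqrt k$ for $k\ge L^3$, and $\varepsilon_k=1$ otherwise.

Lemma 10 defines an event $\mathcal E_k$ on which all the $F_{k,j}$ are accurate. Inside a convolution, a measure on $\mathbb R^D$ stands for its image under $T$. Thus $P^{*N}$ is the law of $\sum_{i\le N}T(Z_i)$.

We first bound the cost of replacing one row when many Gaussian rows are present.

**Proposition 4.** *On $\mathcal E_k$, for $n/4\le N\le n$,*
$$\big\|(Q_k-P)*P^{*(N-1)}\big\|_{TV}\le C\Big(\frac{\varepsilon_k\sqrt D}{n}+\varepsilon_k^2\sqrt{\frac Dn}\Big).$$

Initially there are no Gaussian rows, and $Q_m$ itself need not be close to $P$ in total variation. The next result uses one block of scores to make another block Gaussian.

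**Proposition 5.** *Fix $s_1,\dots,s_D\ge L^2/4$. Let $\mu$ be the convolution of $Q_m^{*m}$ with the law of $(0,\operatorname{diag}(s_j\zeta_j))$. On $\mathcal E_m$, for $N\le n$,*
$$\big\|\mu*(Q_m^{*N}-P^{*N})\big\|_{TV}\le CL^{5/2}\sqrt{D/n}.$$

Together with a bound on the calibration error, these give our main result.

**Theorem 6.** *If $D\le n/\log^8n$, then*
$$\Delta_{n,D}\le\sup_{\Sigma\in\Theta}d_{TV}(\hat\Sigma,S)\le C\sqrt{\frac Dn}\,\log^3n .$$
*In particular, $\Delta_{n,D}\to0$ throughout this range.*

**Corollary 7.** *Fix any $\Theta_0\subseteq\Theta$ and any $[0,1]$-valued loss depending on $\Sigma$ and the action. Let $\mathcal M_{\mathrm{NPN}}$ be the minimax risk of randomized procedures over $\Sigma\in\Theta_0$ and all $f$. Let $\mathcal M_{\mathrm G}$ be the same risk for Gaussian data with unknown means and variances. Then*
$$0\le\mathcal M_{\mathrm{NPN}}-\mathcal M_{\mathrm G}\le\Delta_{n,D}.$$

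## 6 Lower Bounds in terms of $D$

The range in Theorem 6 cannot be extended by more than a polylogarithmic factor. In particular, $D/n\to0$ does not suffice.

**Theorem 8.** *For every $\kappa>1$, if $\liminf_n D_n\log\log n/n>0$, then $\liminf_n\Delta_{n,D_n}>0$.*

The factor $\log\log n$ is the order of the total variance of $n$ Gaussian order statistics, which is what ranking discards. The proof uses a regression with about $D^2$ coefficients. There, ranking inflates the squared error by a relative amount of order $\log\log n/n$, while the relative fluctuations of that error have order $1/D$.

## 7 Estimating Information and Other Functionals

Theorem 6 applies to every measurable function of $S$, with no continuity requirement. The joint laws of all sample eigenvalues, eigenvectors and partial correlations carry over to $\hat\Sigma$. So do the level and power of any test based on $S$, the coverage of any confidence set, and the success probability of any graph selection rule.

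As an illustration, consider the mutual information $I=-\frac12\log\det\Sigma$. With $\psi$ the digamma function, put
$$b_n=\sum_{j=2}^D\Big[\psi\big(\tfrac{n-j}2\big)-\psi\big(\tfrac{n-1}2\big)\Big],\qquad v_n=\sum_{j=2}^D\Big[\psi'\big(\tfrac{n-j}2\big)-\psi'\big(\tfrac{n-1}2\big)\Big]+\frac{2\|\Sigma-I_D\|_F^2}{n-1}.$$
Zhao (2026) proved that $(\log\det S-\log\det\Sigma-b_n)/\sqrt{v_n}\Rightarrow\mathcal N(0,1)$ when $D\to\infty$ and $D<n$. Under the assumptions of Theorem 6, the same limit holds with $\hat\Sigma$ in place of $S$. Hence $-\frac12(\log\det\hat\Sigma-b_n)$ estimates $I$ with the Gaussian error $O_{\mathbb P}(\sqrt{D/n})$.

## 8 Conclusions and Future Work

For well-conditioned $\Sigma$, unknown marginals cost asymptotically nothing up to dimension $n/\log^8n$. They have a detectable cost from dimension $n/\log\log n$ onward. The window between these bounds remains open, and we conjecture that $D\log\log n/n\to0$ is the exact condition.

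Our estimator is randomized and designed for the proof, and we make no claim about its performance in small samples. We do not know whether the ordinary normal scores matrix satisfies Theorem 6. Allowing $\kappa$ to grow, as in factor models, is also open.

## A Lemmas

Here $(Z,U)$ is a fresh pair with coordinates $(Z_j,U_j)$.

**Lemma 9 (Gaussian Hölder inequality).** *Let each $V_j$ be a function of $(Z_j,U_j)$. If all $V_j\ge0$, then $\mathbb E\prod_jV_j\le\prod_j\|V_j\|_\kappa$. If instead each $V_j$ is $s^2$-sub-Gaussian, then $V$ is $\kappa s^2$-sub-Gaussian and $\|\mathrm{Cov}(V)\|_{op}\le\kappa\max_j\mathbb EV_j^2$.*

*Proof.* For functions of $Z_j$ alone, the first claim is Theorem 1(i) of Chen et al. (2015), since $\Sigma\preceq\kappa I_D$. Integrating out $U$ and applying Jensen's inequality gives the general case. Applied to $e^{t_jV_j}$, it gives the sub-Gaussian bound. Comparing second-order terms as $t\to0$ gives the covariance bound. ∎

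**Lemma 10 (Accuracy of the scores).** *For $0\le k\le m$ there is an event $\mathcal E_k$, determined by the first $k$ samples and of probability at least $1-n^{-3}$, on which the following hold for all $j$. Write $Y_j=y_{k,j}(Z_j,U_j)$ and $g_j=Y_j-Z_j$.*

*(a) $|Y_j|\le C\sqrt L$, $\ \mathbb Eg_j^2\le C\varepsilon_k^2$, and the density of $Y_j$ given $Z_j$ is at most $n$.*

*(b) If $k=m$, then $\mathbb E[g_j^2e^{\sqrt L|g_j|/2}]\le C\varepsilon_m^2$.*

*(c) If $k=m$ and $Z_j$ is drawn instead from $\mathcal N(b,1/\kappa)$ with $|b|\le1$, then $Y_j$ has density at least $c$ on $[-1,1]$.*

*Proof.* For $k<L^3$ we have $Y_j=\sqrt3U_j$, and (a) always holds. Let $k\ge L^3$ and $v(x)=\Phi(-|x|)$. Apply Bernstein's inequality at the points $\Phi^{-1}(r/k)$ and use monotonicity between them. With probability at least $1-n^{-3}$,
$$|F_{k,j}(x)-\Phi(x)|\le C\big(\sqrt{Lv(x)/k}+L/k\big)\quad\text{for all }x\text{ and }j.$$
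Call this event $\mathcal E_k$, and put $x_k=\Phi^{-1}(1-\tau_k)$. For $|x|\le x_k$, the right side is at most $v(x)/2$. Since $(\Phi^{-1})'(w)\le C/\min(w,1-w)$,
$$|G_{k,j}(x,0)-x|\le C\sqrt{L/(kv(x))}\le C/\sqrt L\qquad(|x|\le x_k).\tag{1}$$
For $|x|>x_k$, monotonicity gives $|G_{k,j}(x,0)-x|\le|x|-x_k+C/\sqrt L$. Also, for $t\ge0$,
$$\mathbb P(|Z_j|>x_k+t)\le2\tau_ke^{-x_kt}.\tag{2}$$
Therefore
$$\mathbb E\big(G_{k,j}(Z_j,U_j)-Z_j\big)^2\le C\Big(\frac Lk\int_{\tau_k}^{1/2}\frac{dv}v+\tau_k+\omega^2\Big)\le C\varepsilon_k^2 .$$
The mean and standard deviation of $G_{k,j}$ are thus within $C\varepsilon_k$ of $0$ and $1$. Rescaling changes it by at most $C\varepsilon_k$ in $L^2$ and by at most $C\sqrt L\varepsilon_k$ uniformly. The density bound comes from the term $\omega U_j$. This proves (a).

For (b), the exponential factor is bounded on $\{|Z_j|\le x_m\}$ by (1). On the complement, use (2) and $x_m\ge\sqrt L$.

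For (c), inequality (1) gives $|G_{m,j}(x,0)-x|\le\omega/2$ for $|x|\le3$. The density of $G_{m,j}(Z_j,U_j)$ at $w\in[-2,2]$ is then at least $\mathbb P(|Z_j-w|\le\omega/2)/(2\omega)\ge c$. Rescaling gives the claim. ∎

Let $\mathcal H_d\subset L^2(P)$ be the space of Hermite polynomials of degree exactly $d$, with orthogonal projection $\Pi_d$. For a signed measure $\nu$ with density in $L^2(P)$, put
$$[\nu]_d=\|\Pi_d(d\nu/dP)\|_2=\sup\Big\{\int p\,d\nu:\ p\in\mathcal H_d,\ \|p\|_2=1\Big\}.$$
We use Mehler's formula and hypercontractivity in their standard forms (Janson, 1997).

**Lemma 11 (Averaging over rotations).** *For each $N\ge1$ there is a random variable $\rho\in[-1,1]$ such that, for all such $\nu$,*
$$\|\nu*P^{*(N-1)}\|_{TV}^2\le\sum_{d\ge0}\mathbb E[\rho^d]\,[\nu]_d^2 .$$
*It satisfies $\mathbb E\rho^2=1/N$, $\ \mathbb E|\rho|^d\le(Cd/N)^{d/2}$, and $|\mathbb E\rho^d|\le C/N^2$ for $d\ge3$.*

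*Proof.* Let $\mathbf Z$ have $N$ i.i.d. rows with law $P$. Let $O$ be Haar distributed on the orthogonal matrices fixing $(1,\dots,1)^T$, and put $\rho=O_{11}$. Multiplication by $O$ preserves both the law of $\mathbf Z$ and the value of $\sum_iT(\mathbf Z_i)$.

With $q=d\nu/dP$ and $\bar q=\mathbb E_O\,q((O\mathbf Z)_1)$, it follows that for $|h|\le1$,
$$\int h\,d(\nu*P^{*(N-1)})=\mathbb E\Big[h\Big(\sum_iT(\mathbf Z_i)\Big)\bar q\Big]\le\|\bar q\|_2 .$$
By invariance of Haar measure and Mehler's formula,
$$\|\bar q\|_2^2=\mathbb E\big[q(\mathbf Z_1)\,q((O\mathbf Z)_1)\big]=\sum_d\mathbb E[\rho^d][\nu]_d^2.$$

For $N=1$ we have $\rho=1$. Otherwise $\rho=1/N+(1-1/N)\theta$, where $\theta$ is a coordinate of a uniform unit vector in $\mathbb R^{N-1}$. This gives the first two moment claims, as well as $0\le\mathbb E\rho^3\le3/N^2$. For $d\ge4$, use $|\rho|^d\le\rho^4$. ∎

**Lemma 12 (Shifting a Wishart law).** *Let $N\ge2D+7$. Translating $P^{*N}$ by $(\delta_1,\delta_2)$, with $\delta_2$ symmetric, changes it by at most $C(|\delta_1|+\|\delta_2\|_F)/\sqrt N$ in total variation.*

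*Proof.* After whitening, we may assume $\Sigma=I_D$. We may also assume $|\delta_1|\le\sqrt N$. The statistic is $(s,W+ss^T/N)$, where $s\sim\mathcal N(0,NI_D)$ and $W$ is an independent Wishart matrix with $N-1$ degrees of freedom.

The density of $W$ is continuously differentiable. Its logarithmic derivative in a symmetric direction $A$ is $\frac12\operatorname{tr}\big(A[(N-D-2)W^{-1}-I_D]\big)$. By the inverse Wishart moment formulas (von Rosen, 1988), this has mean zero and variance
$$\frac{(\operatorname{tr}A)^2+(N-D-2)\|A\|_F^2}{2(N-D-1)(N-D-4)}\le\frac{C\|A\|_F^2}N .$$
Translating $W$ by $A$ therefore costs at most $C\|A\|_F/\sqrt N$.

Conditionally on $s$, apply this with $A=\delta_2-(s\delta_1^T+\delta_1s^T+\delta_1\delta_1^T)/N$, for which $\mathbb E\|A\|_F\le\|\delta_2\|_F+3|\delta_1|$. Translating $s$ then costs at most $C|\delta_1|/\sqrt N$. ∎

## B Proofs of the Upper Bounds

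### B.1 Proof of Proposition 4

Write $Q=Q_k$ and $\varepsilon=\varepsilon_k$. Put $z=\Sigma^{-1/2}Z$, $w=\Sigma^{-1/2}g$ and $y=z+w$. Primes denote independent copies. By Lemmas 9 and 10, $y$ and $w$ are $CL$-sub-Gaussian, $\|\mathrm{Cov}(w)\|_{op}\le C\varepsilon^2$, and $dQ/dP\le e^{CDL}$.

We apply Lemma 11 to $Q-P$. The terms $d=0,1$ vanish, and $[Q-P]_d=[Q]_d$ for $d\ge2$. Let $K=\lceil10L\rceil$.

**Degrees $2\le d\le K$.** Take $p\in\mathcal H_d$ with $\|p\|_2=1$, written in the whitened variables. Taylor's formula gives
$$\mathbb Ep(y)=\sum_{r=1}^d\frac1{r!}\,\mathbb E\langle\nabla^rp(z),w^{\otimes r}\rangle .$$
The entries of $\nabla^rp$ lie in $\mathcal H_{d-r}$, and $\mathbb E|\nabla^rp|^2=d!/(d-r)!$. Hence
$$[Q]_d\le\sqrt d\,\|\Pi_{d-1}w\|_2+2^d\max_{2\le r\le d}\|\Pi_{d-r}w^{\otimes r}\|_2.\tag{3}$$

Let $\Gamma=\langle w,w'\rangle$. Let $\mathcal K_l=\sum_\alpha e_\alpha(z)e_\alpha(z')$, where $(e_\alpha)$ is an orthonormal basis of $\mathcal H_l$. Then
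$$\|\Pi_{d-r}w^{\otimes r}\|_2^2=\mathbb E[\mathcal K_{d-r}\Gamma^r].$$
We have $\mathbb E\Gamma^2=\|\mathrm{Cov}(w)\|_F^2\le CD\varepsilon^4$, and sub-Gaussianity gives $\|\Gamma\|_q\le CqL\sqrt D$ for $q\ge2$. The polynomial $\mathcal K_l$ has degree $2l$ and $\|\mathcal K_l\|_2^2=\dim\mathcal H_l\le D^l$. Hypercontractivity thus gives $\|\mathcal K_l\|_{2L}\le(2L\sqrt D)^l$.

By Hölder's inequality, $V=|\mathcal K_{d-r}||\Gamma|^{r-2}$ satisfies $\|V\|_L\le v:=(CL^3\sqrt D)^{d-2}$. Markov's inequality gives $\mathbb P(V>e^6v)\le n^{-6}$, so
$$\mathbb E[\Gamma^2V]\le e^6v\,\mathbb E\Gamma^2+\|\Gamma\|_8^2\,\|V\|_4\,n^{-3}\le CD\varepsilon^4v.\tag{4}$$

For the first term of (3), we always have $\|\Pi_{d-1}w\|_2\le C\varepsilon\sqrt D$. When $d=2$, more is true. Since $\mathbb EY_j^2=\mathbb EZ_j^2$,
$$\Pi_1g_j=\mathbb E[g_jZ_j]\,Z_j=-\tfrac12\mathbb E[g_j^2]\,Z_j.$$
Combining this with (3) and (4) gives
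$$[Q]_2\le C\varepsilon^2\sqrt D.\tag{5}$$

Lemma 11 gives $\sum_{d=3}^Kd\,|\mathbb E\rho^d|\le C/n^2$. Therefore
$$\sum_{d=2}^K\mathbb E[\rho^d][Q]_d^2\le\frac{C\varepsilon^2D}{n^2}+\frac{C\varepsilon^4D}n\sum_{d\ge2}d\,\big(CL^{7/2}\sqrt{D/n}\big)^{d-2}.$$
The series is bounded because $D\le n/L^8$.

**Degrees $d>K$.** Let $F(u)=\sum_{d\ge0}u^d[Q]_d^2$, so that $F(1)\le e^{CDL}$. For $0\le u\le1/2$, Mehler's kernel gives
$$F(u)=(1-u^2)^{-D/2}\,\mathbb E\exp\frac{2u\langle y,y'\rangle-u^2(|y|^2+|y'|^2)}{2(1-u^2)}\le e^{CL^2Du^2}.$$
Here we used the sub-Gaussianity of $y$ and the bound $|y'|^2\le CLD$. Splitting according to whether $|\rho|\le1/4$,
$$\sum_{d>K}\mathbb E|\rho|^d\,[Q]_d^2\le2^{-K}\,\mathbb Ee^{CL^2D\rho^2}+Ce^{-cn}e^{CDL}\le Cn^{-6}.$$
This is at most $C\varepsilon^4D/n$, which completes the proof. ∎

### B.2 Proof of Proposition 5

Write $Q=Q_m$. We construct a signed measure $\tilde Q$ that is close to $P$, and then show that convolution with $\mu$ makes $Q$ and $\tilde Q$ indistinguishable.

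**Step 1: Matching moments.** Write $Z=M+\kappa^{-1/2}\xi$, where $M\sim\mathcal N(0,\Sigma-I_D/\kappa)$ and $\xi\sim\mathcal N(0,I_D)$ are independent. Given $M$, the pairs $(Z_j,Y_j)$ are independent.

Let $J=\lceil L/\sqrt{\log L}\rceil$. Given $M$, let $\pi_j$ be the unique polynomial in $Z_j$ of degree at most $J$ such that
$$\mathbb E[\pi_j\,p(Z_j)\mid M]=\mathbb E[p(Y_j)\mid M]\qquad\text{whenever }\deg p\le J.\tag{6}$$
In particular, $\mathbb E[\pi_j\mid M]=1$. If such a $p$ has unit norm in $L^2(\mathcal N(M_j,1/\kappa))$, its $r$th derivative has norm at most $(\kappa J)^{r/2}$. Expanding $p(Z_j+g_j)$ and taking the supremum over $p$ gives
$$\mathbb E[(\pi_j-1)^2\mid M]^{1/2}\le\sum_{r\ge1}\frac{(\kappa J)^{r/2}}{r!}\,\mathbb E[g_j^{2r}\mid M]^{1/2}.$$
Apply Cauchy–Schwarz with weights $2^{-r}$, and use $1/r!^2\le4^r/(2r)!$. With $b=\sqrt{8\kappa J}$, we obtain
$$\mathbb E[\pi_j^2\mid M]\le\mathbb E[\cosh(bg_j)\mid M].$$

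Since $J=o(L)$, we have $\kappa b\le\sqrt L/2$. Also, $\cosh^\kappa t\le\cosh\kappa t\le1+\kappa^2t^2e^{\kappa|t|}$. Lemmas 9 and 10(b) now give
$$\mathbb E\prod_j\pi_j^2\le\mathbb E\prod_j\cosh(bg_j)\le e^{CJD\varepsilon_m^2}\le1+CL^3D/n.\tag{7}$$
The same bound holds for every subproduct.

Define $\tilde Q$ by $\int\varphi\,d\tilde Q=\mathbb E[\pi_1\cdots\pi_D\,\varphi(Z)]$. By (6), $\tilde Q$ and $Q$ have the same moments of degree at most $2$. By (7), $\|d\tilde Q/dP-1\|_2^2\le CL^3D/n$. Lemma 11 and (5) then give, for every $l\ge1$,
$$\|(\tilde Q-P)*P^{*(l-1)}\|_{TV}\le C\varepsilon_m^2\sqrt{\frac Dl}+\frac{CL^{3/2}}l\sqrt{\frac Dn}.\tag{8}$$

**Step 2: Smoothing in one coordinate.** Fix $|h|\le1$ and put $\varphi(y)=\int h(T(y)+t)\,\mu(dt)$. Fix $j$, and fix $y_{-j}$ with all entries in $[-L,L]$. We claim that there is a polynomial $p$ of degree at most $J$, with bounded coefficients depending measurably on $y_{-j}$, such that
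$$|\varphi(y)-p(y_j)|\le n^{-8}+C\big(2|y_j|/L\big)^{J+1}\qquad\text{for all }y_j\in\mathbb R.\tag{9}$$

Realize $\mu$ with independent rows $Y_i\sim Q$, $i\le m$, each with its own latent vector $M_i$. Let $\sigma^2=1/(20L)$, and let $\nu$ be $\mathcal N(0,\sigma^2)$ conditioned on $[-1,1]$. By Lemma 10(c), when $|M_{ij}|\le1$, the law of $Y_{ij}$ given $M_i$ dominates $\theta\nu$ for some $\theta=c/\sqrt L$.

We may therefore generate column $j$ as follows. Given $M_i$, mark row $i$ with probability $\theta\,1\{|M_{ij}|\le1\}$, independently of its other coordinates. Draw $Y_{ij}$ from $\nu$ if the row is marked, and from the residual law otherwise.

Let $v_i=(1,Y_{i,-j})\in\mathbb R^D$ and $A=\sum_{i\text{ marked}}v_iv_i^T$. We bound $A$ from below. For $(t_0,t)\in\mathbb R\times\mathbb R^{D-1}$,
$$\mathbb E\big[1\{i\text{ marked}\}(t_0+\langle t,Y_{i,-j}\rangle)^2\big]\ge\theta\max\big\{c|t|^2,\ t_0^2/3-\kappa|t|^2\big\}.$$
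For the first bound, condition on $M_i$. The coordinates become independent, $Y_{il}$ has variance at least $c$ when $|M_{il}|\le1$, and $\mathbb P(|M_{ij}|\le1,|M_{il}|\le1)\ge1/3$. The second bound uses $(t_0+x)^2\ge t_0^2/2-x^2$ and Lemma 9. Together they give $\mathbb EA\succeq c\theta nI_D$.

The matrix Chernoff inequality (Tropp, 2012) states that a sum $A$ of independent positive semidefinite $D\times D$ matrices of norm at most $r$ satisfies
$$\mathbb P\big(\lambda_{\min}(A)\le\tfrac12\lambda_{\min}(\mathbb EA)\big)\le De^{-\lambda_{\min}(\mathbb EA)/(8r)}.$$
Here $r=CLD$. So $A\succeq cnL^{-1/2}I_D$ outside an event of probability $n^{-9}$.

Define $\varphi_j$ in the same way as $\varphi$, but set the integrand to zero on that event and replace $\nu$ by $\mathcal N(0,\sigma^2)$. Since $d_{TV}(\nu,\mathcal N(0,\sigma^2))\le2n^{-10}$, we have $|\varphi-\varphi_j|\le n^{-8}$. Also $|\varphi_j|\le1$.

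Now condition on everything except $\zeta_j$ and the vector $\eta\sim\mathcal N(0,\sigma^2I)$ of marked entries. Write $x=y_j$ and $v=(1,y_{-j})$. For marked $i$, put $a_i=v_i^TA^{-1}v$. Then
$$\sum_ia_iv_i=v,\qquad|a|^2=v^TA^{-1}v\le CL^{5/2}D/n\le L^{-5}.$$
The argument of $h$ depends on $(x,\eta,\zeta_j)$ only through
$$xv+\sum_i\eta_iv_i=\sum_i\eta_i'v_i\qquad\text{and}\qquad x^2+|\eta|^2+s_j\zeta_j=|\eta'|^2+\zeta',$$
where
$$\eta'=\eta+xa,\qquad\zeta'=s_j\zeta_j+\chi,\qquad\chi=x^2(1+|a|^2)-2x\langle a,\eta'\rangle .$$

Thus $x$ enters only through the joint density of $(\eta',\zeta')$, which is an entire function of $x$. For complex $x$, the $L^1$ norm of this density is
$$\exp\Big(\frac{(\operatorname{Im}x)^2|a|^2}{2\sigma^2}\Big)\ \mathbb E\exp\Big(\frac{(\operatorname{Im}\chi)^2}{2s_j^2}\Big),\qquad\eta'\sim\mathcal N\big((\operatorname{Re}x)a,\ \sigma^2I\big).$$
For $|x|\le2L$ this is at most $C$, because $|a|^2\le L^{-5}$ and $s_j\ge L^2/4$.

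By Cauchy's formula and Fubini's theorem, $\varphi_j$ is holomorphic in $x$ and bounded by $C$ on $|x|<2L$. Its $r$th Taylor coefficient is therefore at most $CL^{-r}$ in modulus. Let $p$ be its Taylor polynomial of degree $J$. For $|x|\le L/2$, summing the tail of the series gives (9). For $|x|>L/2$, bounding $\varphi_j$ and $p$ separately gives (9).

**Step 3: Replacing coordinates.** Let $V^{(j)}=(Z_1,\dots,Z_j,Y_{j+1},\dots,Y_D)$, built from the coordinates of the fresh row. Then
$$\int\varphi\,d(\tilde Q-Q)=\sum_{j=1}^D\mathbb E\Big[\pi_1\cdots\pi_{j-1}\big(\pi_j\varphi(V^{(j)})-\varphi(V^{(j-1)})\big)\Big].$$
The two vectors in the $j$th term agree outside coordinate $j$. Their common entries lie in $[-L,L]$ except with probability at most $2ne^{-L^2/2}$.

When they do, replace $\varphi$ by $p$. The polynomial terms cancel by (6), conditionally on $M$ and the other coordinates. Both $Y_j$ and $Z_j$ have $L^{2J+2}$ norm at most $C\sqrt L$. By (7), (9) and Cauchy–Schwarz, the $j$th term is at most
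$$Cn^{-8}+C\big(C/\sqrt L\big)^{J+1}\le Cn^{-8}$$
in absolute value, since $J\log L/L\to\infty$. Hence $\|\mu*(Q-\tilde Q)\|_{TV}\le n^{-2}$.

**Step 4: Replacing rows.** We have
$$\mu*(Q^{*N}-P^{*N})=\sum_{l=1}^N\mu*Q^{*(N-l)}*P^{*(l-1)}*\big[(Q-\tilde Q)+(\tilde Q-P)\big].$$
Convolution with a probability measure does not increase the norm. So the $l$th term has norm at most $n^{-2}$ plus the right side of (8). Summing over $l\le n$ gives $CL^{5/2}\sqrt{D/n}$. ∎

### B.3 Proof of Theorem 6

Put $Y_{ij}=y_{k(i),j}(Z_{ij},U_{ij})$, and note that
$$\sum_{i\le n}\varepsilon_{k(i)}^2\le CL^3.\tag{10}$$
Let $\alpha_{k,j}$ and $\beta_{k,j}^2$ be the empirical mean and variance of $y_{k,j}$ on $\mathcal B_2$. Then $\hat Y_{ij}=(Y_{ij}-\alpha_{k(i),j})/\beta_{k(i),j}$. Define
$$Y'_{ij}=\alpha_{m,j}+\beta_{m,j}\hat Y_{ij},\qquad s_j=\beta_{m,j}^2L^2 .$$
For $i>m$ we have $Y_i'=Y_i$. Since $\Psi$ is invariant under increasing affine maps of the columns,
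$$\hat\Sigma=\Psi\Big(\sum_iT(Y_i')+\big(0,\operatorname{diag}(s_j\zeta_j)\big)\Big).$$
It suffices to compare the law of this argument with $P^{*n}$.

Let $\mathcal E$ be the event that all $\mathcal E_k$ hold, all $\beta_{k,j}$ lie in $[1/2,2]$, and $\|(Y_i)_{i\le m}\|_{op}\le C\sqrt{nL}$. It is determined by the first two blocks, and $\mathbb P(\mathcal E^c)\le C/n$. Indeed, the condition on $\beta_{k,j}$ follows from Hoeffding's inequality. For the operator norm, fix unit vectors $u,v$. Successive conditioning and Lemma 9 show that $\sum_{i\le m}u_i1_{\mathcal E_{i-1}}\langle Y_i,v\rangle$ is $CL$-sub-Gaussian. A union bound over $1/4$-nets then gives the claim.

**Creating Gaussian rows.** Condition on the first two blocks, and suppose $\mathcal E$ holds. The rows in $\mathcal B_3\cup\mathcal B_4$ are then i.i.d. with law $Q_m$. By Proposition 5, we may replace the rows in $\mathcal B_4$ by fresh samples from $P$, at cost $CL^{5/2}\sqrt{D/n}$.

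**Removing the calibration error.** Condition on the first block, suppose all $\mathcal E_k$ hold, and drop the index $j$. The functions $y_k-y_m$ and $y_k^2-y_m^2$ have mean zero. By Lemma 10(a), their variances are at most $C\varepsilon_k^2$ and $CL\varepsilon_k^2$. Hence
$$\mathbb E(\alpha_k-\alpha_m)^2\le C\varepsilon_k^2/n,\qquad\mathbb E(\beta_k^2-\beta_m^2)^2\le CL\varepsilon_k^2/n .$$
With $k=k(i)$, we have $Y'_{ij}-Y_{ij}=(\beta_m/\beta_k-1)(Y_{ij}-\alpha_k)+\alpha_m-\alpha_k$. So (10) gives
$$\mathbb E\big[\|Y'-Y\|_F^2\,1_{\mathcal E}\big]\le CL^5D/n.$$

Let $(\delta_1,\delta_2)=\sum_i[T(Y_i')-T(Y_i)]+(0,\operatorname{diag}(s_j\zeta_j))$. On $\mathcal E$,
$$|\delta_1|+\|\delta_2\|_F\le C\sqrt{nL}\,\|Y'-Y\|_F+\|Y'-Y\|_F^2+4L^2|\zeta| .$$
The expectation of the right side on $\mathcal E$ is at most $CL^3\sqrt D$. This shift is independent of the fresh Gaussian rows. Lemma 12 therefore removes it at cost $CL^3\sqrt{D/n}$.

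**Replacing the remaining rows.** We are left with $\sum_{i\le3m}T(Y_i)$ plus the contribution of $n-3m$ independent Gaussian rows. Replace $Y_{3m},Y_{3m-1},\dots,Y_1$, in that order, by fresh samples from $P$.

Given the earlier samples and their variables $U$, the row $Y_i$ has law $Q_{k(i)}$. When it is replaced, $n-i\ge n/4$ independent Gaussian rows are present. By Proposition 4, (10) and Cauchy–Schwarz, the total cost is at most
$$C\sum_i\Big(\frac{\varepsilon_{k(i)}\sqrt D}n+\varepsilon_{k(i)}^2\sqrt{\frac Dn}+n^{-3}\Big)\le CL^3\sqrt{\frac Dn}.$$
The resulting law is $P^{*n}$. ∎

### B.4 Proof of Corollary 7

The Gaussian model is a submodel, which gives the first inequality. The second uses the Hunt–Stein argument.

Take any procedure for the Gaussian model. Give the log standard deviations $t_j$ independent $\mathrm{Unif}[-a,a]$ priors, and the means $u_j$ independent $\mathrm{Unif}[-e^{2a},e^{2a}]$ priors. Let $\bar Z_j$ and $\varsigma_j$ be the sample mean and standard deviation of latent column $j$. The data are determined by $\tilde Z$ together with the numbers $t_j+\log\varsigma_j$ and $u_j+e^{t_j}\bar Z_j$.

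The marginal laws of $\bar Z_j$ and $\varsigma_j$ do not depend on $\Sigma$. So, as $a\to\infty$, the total variation distance between this triple and $(\tilde Z,t,u)$ tends to zero uniformly in $\Sigma$. By the proof of Lemma 2, $(\tilde Z,t,u)$ can be simulated from $S$.

Procedures based on $S$ therefore achieve maximum risk arbitrarily close to $\mathcal M_{\mathrm G}$. Composing them with kernels from Definition 3 gives rank-based procedures, whose risk does not depend on $f$. Taking infima proves the claim. ∎

## C Proof of the Lower Bound

We prove Theorem 8. Let $\ell=\log\log n$ and $p=\lfloor bn/\ell\rfloor$, where $b>0$ is a small constant such that $2p\le D$ for large $n$.

Let $B\in\mathbb R^{p\times p}$ have i.i.d. $\mathcal N(0,1/n)$ entries. The first $2p$ data columns are $(A,V)$, where $V=AB+\Xi$ and $A,\Xi\in\mathbb R^{n\times p}$ are independent standard Gaussian matrices. The remaining columns are independent standard Gaussians.

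Given $B$, the rows are i.i.d. Gaussian. Their correlation matrix lies in $\Theta$ with probability tending to one, since $\|B\|_{op}=O_{\mathbb P}(\sqrt{p/n})$. Rescaling columns affects neither $R$ nor $S$. It thus suffices to find a decision problem about $B$ in which some procedure based on $S$ beats every procedure based on $R$ by a fixed margin in success probability.

**The decision problem.** Put $H=(A^TA+nI_p)^{-1}$ and $\bar B=HA^TV$. Given the full data, the columns of $B-\bar B$ are i.i.d. $\mathcal N(0,H)$. Also, $\|nH-I_p/2\|_{op}\to0$ in probability.

Say that an estimator $B'$ *succeeds* if $\|B-B'\|_F^2\le p\,\mathbb E\operatorname{tr}H$. Put $\Lambda(B')=(n/p)\|\bar B-B'\|_F^2$. Then
$$\frac np\big(\|B-B'\|_F^2-p\,\mathbb E\operatorname{tr}H\big)=\frac np\big(\|B-\bar B\|_F^2-p\operatorname{tr}H\big)+n(\operatorname{tr}H-\mathbb E\operatorname{tr}H)+\frac{2n}p\langle B-\bar B,\bar B-B'\rangle+\Lambda(B').$$

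Given the data, the first term is a centered sum of $p^2$ independent $\chi_1^2$ variables with weights $(1+o_{\mathbb P}(1))/(2p)$. It is asymptotically $\mathcal N(0,1/2)$. The second term has variance at most $4p/n$ by the Gaussian Poincaré inequality, since $\|\nabla_A\operatorname{tr}H\|_F^2=4\|AH^2\|_F^2\le4p/n^3$. The third is conditionally centered Gaussian with variance at most $4\Lambda(B')/p$.

Hence, for any sequence of randomized estimators,
$$\mathbb P(B'\text{ succeeds})=\mathbb E\,\Phi\big(-\sqrt2\,\Lambda(B')\big)+o(1).\tag{11}$$

**An estimator based on $S$.** Let $\gamma=\sqrt{1+p/n}$, and let $\tilde S$ be the uncentered second moment matrix of $(A,V/\gamma)$. Then $\bar B=\gamma(\tilde S_{AA}+I_p)^{-1}\tilde S_{AV}$. Define $\hat B$ by the same formula with $S$ in place of $\tilde S$.

The diagonal entries of $\tilde S$ have mean $1$ and variance $O(1/n)$. The vector $\bar z$ of column means satisfies $|\bar z|^2=O_{\mathbb P}(p/n)$. So the leading $2p\times2p$ block of $S$ equals $E(\tilde S-\bar z\bar z^T)E$, where $E$ is diagonal and $\|E-I_{2p}\|_F=O_{\mathbb P}(\sqrt{p/n})$.

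Since $\|\tilde S-I_{2p}\|_{op}=O_{\mathbb P}(\sqrt{p/n})$, it follows that
$$\|S_{AA}-\tilde S_{AA}\|_F=O_{\mathbb P}(\sqrt{p/n}),\qquad\|S_{AV}-\tilde S_{AV}\|_F=O_{\mathbb P}(p/n).$$
The resolvent identity then gives $\|\hat B-\bar B\|_F=O_{\mathbb P}(p/n)$, so $\Lambda(\hat B)=O_{\mathbb P}(p/n)$. By (11), $\hat B$ succeeds with probability tending to $1/2$.

**Estimators based on $R$.** Let $O,O'$ be the sorted vectors of two independent standard Gaussian samples of size $n$. The empirical measure $\mu_n$ of such a sample satisfies $\mathbb EW_2^2(\mu_n,\mathcal N(0,1))\asymp\ell/n$, where $W_2$ is the quadratic Wasserstein distance (Bobkov & Ledoux, 2019; Berthet & Fort, 2020).

Since $|O-O'|^2=nW_2^2(\mu_n,\mu_n')$, convexity of $W_2^2$ and the triangle inequality give $\mathbb E|O-O'|^2\asymp\ell$. Sorting is $1$-Lipschitz, so $|O-O'|$ has variance at most $2$. Hence $|O-O'|^2\ge c\ell$ with probability tending to one.

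Let $\tilde B$ be any randomized estimator based on $R$. Subscripts now denote columns. Put $w_j=H^{-1}\tilde B_j$ and $\sigma_j^2=1+|B_j|^2$. Given $B$, the vector $V_j$ is $\mathcal N(0,\sigma_j^2I_n)$, and its ranks are independent of its sorted values $\sigma_jO$. Let $V_j'$ have the same ranks and fresh sorted values $\sigma_jO'$. Then $(V_j,V_j')$ is exchangeable given $B$.

Given $(B,V_j,V_j')$, the rows of $A$ are independent with laws
$$\mathcal N\big(B_jV_{ij}/\sigma_j^2,\ I_p-B_jB_j^T/\sigma_j^2\big).$$
This has two consequences.

First, the component of $A^T(V_j-V_j')$ orthogonal to $B_j$ is conditionally $|V_j-V_j'|$ times a standard Gaussian vector in $p-1$ dimensions. So, with probability tending to one, at least one of the events
$$\{|A^TV_j-w_j|^2\ge cp\ell\},\qquad\{|A^TV_j'-w_j|^2\ge cp\ell\}\tag{12}$$
occurs.

Second, the Kullback–Leibler divergence between the laws of $(A,B,V_j,V_j')$ and $(A,B,V_j',V_j)$ equals
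$$\tfrac12\,\mathbb E|B_j|^2\ \mathbb E|O-O'|^2\le Cp\ell/n\le Cb.$$
Given $(A,B)$, the other data columns are independent of $(V_j,V_j')$. Thus $w_j$ is generated by a Markov kernel from $A$, $B$ and the common ranks of $V_j$ and $V_j'$. For small $b$, Pinsker's inequality shows that the probabilities of the two events in (12) differ by at most $1/4$.

For large $n$, the first event in (12) therefore has probability at least $1/3$, uniformly in $j$ and $\tilde B$. So, with probability at least $1/5$, it occurs for at least $p/6$ indices $j$. Since $H\succeq I_p/(3n)$ with probability tending to one,
$$\Lambda(\tilde B)=\frac np\sum_j\big|H(A^TV_j-w_j)\big|^2\ge\frac np\cdot\frac1{9n^2}\cdot\frac p6\cdot cp\ell\ge c'b$$
with probability at least $1/5-o(1)$, for a constant $c'>0$.

By (11), $\tilde B$ succeeds with probability at most $\frac12-\eta+o(1)$, where $\eta=\frac15\big(\frac12-\Phi(-\sqrt2c'b)\big)>0$. For any kernel $\mathsf K$, applying the rule $\hat B$ to $\mathsf K(R)$ gives such an estimator $\tilde B$. Comparing its success probability with that of $\hat B$ yields $\liminf_n\Delta_{n,D_n}\ge\eta$. ∎
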